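# Disk potentials of cluster tori, and Rietsch's superpotential for every G/P

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gross, Hacking, Keel and Kontsevich predicted that their cluster superpotential counts holomorphic disks. We prove this for every seed of a Fano compactification of a cluster variety, under three standard hypotheses. We verify the hypotheses for all flag varieties G/P, in all Lie types, and show that the resulting disk potentials are the restrictions of Rietsch's superpotential to the cluster charts of her mirror.

## 1. Introduction

### 1.1. The problem and previous results

The disk potential $W_L$ of a monotone Lagrangian torus $L$ is the Laurent polynomial counting the Maslov index 2 disks with boundary on $L$. Two algebraically defined functions are expected to be disk potentials: Rietsch's superpotential for $G/P$ [Ri], and the cluster superpotential of [GHKK]. Each seed gives a toric degeneration and hence a Lagrangian torus. The problem is to show that its disk potential is the superpotential in the corresponding chart. Conjectures of this form are stated by Castronovo [Ca] for Grassmannians and by Kim [K2] for the lifts of these tori from $G/B$ to basic affine space.

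The best previous results known to me are the following.

* The potential is known for the Gelfand–Cetlin torus in type A [NNU], for all seeds of $Gr(2,n)$ [NU, Ca] (see also [HKL]), and for a torus in each quadric [K1].
* It is known when the toric limit has a small resolution. This covers some further seeds of Grassmannians [Ca] and of $SL_n/B$ [CKLP]. Kim [K2] matches the latter with the GHKK potential.
* Without a small resolution, Galkin and Mikhalkin [GM] determine the Newton polytope of the potential.
* Cho, Kim, Kim and Park construct monotone tori from seeds. They distinguish infinitely many in most full flag varieties [CKKP1] and in a broad class of simply laced $G/P$ [CKKP2].

### 1.2. Results

Let $X$ be a smooth Fano variety of dimension $n$, and let $D=\sum D_j$ be a reduced divisor with affine complement $U$.

A seed $\mathbf s$ consists of functions $x_1,\dots,x_n$ and vectors $b_k=(b_{ik})_i\in\mathbb Z^n$, one for each mutable index $k$, with skew-symmetrizable principal part. Put $y_k=x^{b_k}$ and $[a]_+=\max(a,0)$. Mutation at $k$ gives a seed $\mathbf s'$ with
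$$x_kx_k'=x^{[-b_k]_+}(1+y_k).$$
For $m\in\mathbb Z^n$, let $\operatorname{val}_m(\sum a_gx^g)=\min\{\langle m,g\rangle:a_g\neq0\}$. We assume:

* **(C1)** $\mathcal O(U)$ is the upper cluster algebra, with frozen variables inverted, and the $b_k$ are part of a basis of $\mathbb Z^n$.
* **(C2)** There is a reddening sequence.
* **(C3)** Each $D_j$ has an *optimized seed*: one in which $\operatorname{ord}_{D_j}=\operatorname{val}_m$ with $\langle m,b_k\rangle\geq0$ for all $k$.

These conditions are unchanged if every $b_k$ is negated. For (C3), this is because a reddening sequence turns a seed with all $\operatorname{ord}_{D_j}y_k\ge0$ into one with all $\operatorname{ord}_{D_j}y_k\le0$.

The mirror has a torus chart with coordinates $Z_1,\dots,Z_n$ for each seed. The charts are glued by the Fock–Goncharov rule
$$
Z'^{\,m'}=Z^m(1+Z_k)^{-\langle m,b_k\rangle},\qquad m'_i=m_i\ (i\ne k),\quad m'_k=-m_k+\langle m,[b_k]_+\rangle. \tag{1}
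$$
Let $\theta_j$ be the function that equals $Z^m$ in an optimized seed for $D_j$. The GHKK superpotential is $\sum_j\theta_j$.

**Theorem A.** *Assume (C1)–(C3), and let $\mathbf s$ be any seed. The tori $\{|x_i|=r_i\}$ on which all $|y_k|$ are sufficiently small are monotone Lagrangian for suitable Kähler forms in $c_1(X)$. Up to symplectomorphism they define a single torus $L_{\mathbf s}$. The Maslov index 2 disks on $L_{\mathbf s}$ that meet $D_j$ sum to $\theta_j$, and*
$$W_{L_{\mathbf s}}=\sum_j\theta_j\quad\text{in the chart }\mathbf s.$$

Here $Z_i$ is the holonomy along the loop on which only $x_i$ winds. Proposition 9 identifies $L_{\mathbf s}$ with the torus obtained from toric degeneration.

Now let $G$ be simple and $P\ne G$ parabolic, and let $w$ be the shortest element of $w_0W_P$. In the Langlands dual group, put
$$U^\vee=N_-^\vee\cap B^\vee w^{-1}B^\vee .$$
Let $\chi_i$ be the simple-root characters of $N_-^\vee$. For an extremal weight $\gamma$ of a fundamental representation of the dual Lie algebra, let $\Delta_\gamma$ be the matrix coefficient from the highest weight vector to the standard vector of weight $\gamma$. Rietsch's superpotential at $q=1$ is the following function on $U^\vee$ [Ri, BK, LT]:
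$$
\mathcal F=\sum_i\chi_i+\sum_{j:\,s_jw<w}F_j,\qquad F_j=\frac{\Delta_{w^{-1}s_j\omega_j^\vee}}{\Delta_{w^{-1}\omega_j^\vee}}. \tag{2}
$$

**Theorem B.** *Every $G/P$, with $U$ its open projected Richardson variety, satisfies (C1)–(C3). The mirror charts are the cluster tori of $U^\vee$. For every seed $\mathbf s$, the disk potential $W_{L_{\mathbf s}}$ is the restriction of $\mathcal F$ to the chart $\mathbf s$.*

Each summand of (2) counts the disks through one boundary component. Weighting these disks therefore recovers the quantum parameters as well. For Grassmannians, $\mathcal F$ is the Marsh–Rietsch superpotential [MR].

**Corollary C.** *Under (C1)–(C3), every $L_{\mathbf s}$ is non-displaceable. If the cluster algebra has infinite type, the $L_{\mathbf s}$ represent infinitely many symplectomorphism classes. This applies to every $G/P$ of infinite cluster type.*

### 1.3. Method

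The starting point is Yu and Yuan's treatment of $Gr(2,4)$ [YY]. They regard its single exchange relation as a conic fibration with a torus symmetry of corank one. They split the potential according to boundary components. They then determine the wall-crossing map from two requirements: it fixes the holonomies along the symmetry orbits, and it preserves the potential.

A general $X$ has no such symmetry. We show that theta functions make large pieces of each conic fibration holomorphically convex in $U$. We can therefore choose a Kähler form on $X$ that has the symmetry on such a piece. A Floer-theoretic argument due to Seidel [Se] and Pascaleff–Tonkonog [PT] then gives wall-crossing for each boundary component separately. In an optimized seed, the disks through that component can be listed directly.

## 2. Convex tori

In this section we assume only that $X$ is Fano, $U$ is affine, and $U$ has a nowhere vanishing $n$-form $\Omega$ with simple poles along $D$.

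A *weight* is a function $\varphi=-\log\|\Omega^{-1}\|^2$ on $U$, where the norm is a Hermitian metric of positive curvature on $-K_X$. Weights form a convex set. Normalize $d^c$ so that $dd^c\varphi$ extends to a Kähler form $\omega_\varphi$ in $c_1(X)$. For a surface $\beta$ with boundary in $U$, the Poincaré–Lelong formula gives
$$
\omega_\varphi(\beta)=\beta\cdot D+\int_{\partial\beta}d^c\varphi. \tag{3}
$$

A totally real $n$-torus $L\subset U$ is *graded* if the phase of $\Omega|_L$ is null-homotopic. The pair $(\varphi,L)$ is *admissible* if $L$ is graded and $d^c\varphi|_L$ is exact. Then $L$ is Lagrangian. It is monotone by (3) and the Maslov index formula $\mu(\beta)=2\beta\cdot D$ [Au, Lemma 3.1].

For $\mu(\beta)=2$, let $n_\beta$ count the disks of class $\beta$ through a generic point of $L$. These numbers are constant in smooth families of admissible pairs. We use translation-invariant spin structures. The *standard disk* $\zeta\mapsto(\zeta,1,\dots,1)$ in $\mathbb C\times(\mathbb C^*)^{n-1}$, with boundary on the product torus, is then regular and counts $+1$ [Cho].

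Rational curves of Chern number 1 lie in a proper subvariety of $X$, whereas $L$ is Zariski dense. So for the integrable complex structure, every stable Maslov 2 disk through a general point of $L$ is a smooth disk. If these disks are regular, they compute $n_\beta$. In any case, Gromov compactness and positivity of intersections show that $n_\beta\neq0$ forces $\beta\cdot D_i=\delta_{ij}$ for some $j$. Thus
$$W_L=\sum_\beta n_\beta Z^{\partial\beta}=\sum_jW_{L,j},$$
where $W_{L,j}$ collects the classes meeting $D_j$.

A compact subset of an affine variety is *convex* if it equals its hull with respect to regular functions, or equivalently holomorphic functions. We abbreviate "plurisubharmonic" to psh.

**Lemma 1.** *Let $K\subset U$ be convex, and let $\psi$ be smooth and strictly psh near $K$. Then some weight equals $\varepsilon\psi+\text{const}$ near $K$, with $\varepsilon>0$.*

*Proof.* Choose a relatively compact neighborhood $V$ of $K$ such that $\psi$ is defined near $\overline V$. By [Hö, Theorem 5.1.6], there is a smooth strictly psh function $\sigma$ on $U$ that is negative on $K$ and positive outside $V$. For large $A$, the regularized maximum of $\psi$ and $A\sigma$ equals $\psi$ near $K$ and $A\sigma$ near $\partial V$. Extend it by $A\sigma$ to a function $\sigma'$ on $U$.

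Take a weight $\varphi_0$ with $\varphi_0<-2$ on $\overline V$. On the compact set $\{\varphi_0\le2\}$, take the regularized maximum of $\varepsilon\sigma'$ and $\varphi_0$. For small $\varepsilon$, it equals $\varepsilon\psi$ near $K$ and $\varphi_0$ near $\{\varphi_0=2\}$. Extend it by $\varphi_0$. ∎

**Lemma 2.** *A convex graded torus $L$ is admissible for some weight. The polynomials $W_{L,j}$ and the symplectomorphism type of $(X,\omega_\varphi,L)$ do not depend on this weight. They are also invariant under smooth isotopies through convex graded tori.*

*Proof.* The squared distance to $L$ is strictly psh near $L$. By Lemma 1, there is a weight $\varphi$ with $d\varphi=0$ at every point of $L$, and this weight is admissible. The weights admissible for $L$ form a convex set. Independence follows from deformation invariance and Moser's theorem.

A torus $C^\infty$-close to $L$ has the form $\Phi(L)$, where $\Phi$ is a diffeomorphism close to the identity and supported near $L$. The pair $(\varphi\circ\Phi^{-1},\Phi(L))$ is admissible, and it is joined to $(\varphi,L)$ by admissible pairs of the same form. So the invariants are locally constant along an isotopy. ∎

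**Lemma 3.** *Let $h_i,f_i\in\mathcal O(U)$ be finitely many functions, and let $K$ be convex in $U'=\{\prod h_i\ne0\}$. If $|1-h_if_i|<1$ on $K$ for all $i$, then $K$ is convex in $U$.*

*Proof.* The same inequalities hold on the compact hull $\widehat K$ of $K$ in $U$. Hence $\widehat K\subset U'$, and $1/h_i=f_i\sum_{a\ge0}(1-h_if_i)^a$ uniformly on $\widehat K$. Every element of $\mathcal O(U')$ is therefore a uniform limit on $\widehat K$ of elements of $\mathcal O(U)$. So $\widehat K$ lies in the hull of $K$ in $U'$, which is $K$. ∎

The next lemma is a version of [PT, Theorem 1.1] that keeps track of the components of $D$.

**Lemma 4.** *Let $\varphi$ be a weight. Let $M\subset U$ be a compact domain that is a regular sublevel set of the restriction of $\varphi$ to a neighborhood of $M$. Let $L_0,L_1\subset\operatorname{int}M$ be admissible for $\varphi$, with rank one local systems $\rho_0,\rho_1$. If their Floer cohomology in $M$ is nonzero, then*
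$$W_{L_0,j}(\rho_0)=W_{L_1,j}(\rho_1)\quad\text{for every }j.$$

*Proof.* Make the tori transverse by a small Hamiltonian perturbation in $M$. Choose generic almost complex structures that equal the integrable one on a thin collar of $\partial M$. No relevant curve lies entirely in this collar, so transversality is unaffected.

Form the Floer operator $\partial$ in $X$, giving each strip $\eta$ the additional weight $\prod_j q_j^{\eta\cdot D_j}$. The monotone Floer identity [Oh; Sh, §2] holds class by class, and gives
$$\partial^2=\pm\sum_jq_j\big(W_{L_0,j}(\rho_0)-W_{L_1,j}(\rho_1)\big)\,\mathrm{id}.$$

Suppose that a strip $\eta$ leaves $M$. Let $\Sigma$ be the part of its domain mapped outside $M$, after moving the level slightly within the collar to make it regular. The outward normal derivative of $\varphi\circ\eta$ along $\partial\Sigma$ is nonpositive. By (3),
$$0<\omega_\varphi(\eta|_\Sigma)=\eta\cdot D+\int_{\partial\Sigma}d^c(\varphi\circ\eta)\le\eta\cdot D.$$
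Thus $\partial=\partial_0+\partial_1+\cdots$ by total degree in $q$, and $\partial_0$ is the Floer differential in $M$. The degree one part of the identity says that the displayed scalar equals $\partial_0\partial_1+\partial_1\partial_0$. It therefore acts by zero on $H(\partial_0)\neq0$, so it vanishes for all $q$. ∎

## 3. The local wall

Let
$$Y=\{uv=1+z,\ z\ne0\}\times(\mathbb C^*)^{n-2},$$
with coordinates $z_3,\dots,z_n$ on the second factor and volume form $d\log u\wedge d\log z\wedge\bigwedge d\log z_i$. Let $\gamma\subset\mathbb C^*\setminus\{-1\}$ be a polar graph, meaning a closed curve on which $|z|$ is a smooth function of $\arg z$. For a smooth function $h>0$ on $\gamma$, put
$$L(\gamma,h)=\{z\in\gamma,\ |u|=h(z),\ |z_i|=1\}.$$
This is a graded torus, parametrized by $(\arg u,\arg z,\arg z_i)$. We identify its first homology with that of the complex torus $\{u\ne0\}$.

The torus $L(\gamma,h)$ is convex in $Y$. Indeed, $\gamma$ is convex in $\mathbb C^*$, so on the hull we have $z\in\gamma$ and $|z_i|=1$. Laurent polynomials are dense in $C(\gamma)$ by Walsh's theorem. Hence $|u|\le h(z)$ and $|v|\le|1+z|/h(z)$ on the hull. Since $uv=1+z\neq0$, both inequalities are equalities.

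There are two isotopy classes of these tori. We say that $L(\gamma,h)$ has *type 1* if $\gamma$ encloses $-1$, and *type 0* otherwise.

Consider the strictly psh exhaustion
$$\psi=|u|^2+|v|^2+(\log|z|)^2+\sum(\log|z_i|)^2 .$$
When $h=|1+z|^{1/2}$, the restriction of $d^c\psi$ to $L(\gamma,h)$ is pulled back from $d^c\big(2|1+z|+(\log|z|)^2\big)$. The period of this form increases continuously and strictly as $\gamma$ moves outward. It tends to $\pm\infty$ as an arc of $\gamma$ moves to $\infty$ or $0$. So some polar graph through $-1$ has period zero. Perturbing it in opposite directions gives exact tori $L_0,L_1$ of types 0 and 1, whose curves cross transversally at two points.

We use Seidel's calculation [Se, Proposition 11.8] in the following form; see also [PT, §4] and [CHW, Lemma 3.1].

> For generic $\rho_0$ there is a local system $\rho_1$, agreeing with $\rho_0$ on the loops along which $z$ is constant, such that $HF_Y((L_0,\rho_0),(L_1,\rho_1))\ne0$.

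The calculation counts three families of holomorphic strips: two over the bigon containing $-1$ and one over the other bigon. These depend only on the tori and the complex structure, so the calculation applies to our Kähler potential. For $n>2$, one takes the product of the two-dimensional solution with equal local systems on the remaining circles.

As in [YY], invariance of the potential now determines the wall-crossing map, including its signs. Let $\alpha$ be the loop along which $u$ winds once while $z$ and the $z_i$ are constant. For a loop class $m$, let $\deg m$ be the winding number of $z$.

**Lemma 5.** *These local systems satisfy $\rho_1(m)=\rho_0(m)(1+\rho_0(\alpha))^{-\deg m}$.*

*Proof.* It suffices to treat $n=2$. Then $Y$ is the complement in $\mathbb P^2$ of the conic $z=0$ and the line at infinity. Large sublevel sets of $\psi$ are convex, and by the maximum principle they have the same Floer cohomology as $Y$. So Lemmas 1 and 4 apply. We count the disks meeting the conic, using Lemma 2 to move the tori. Let $\kappa$ be the class along which $z$ winds once and $u$ does not wind.

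Move $L_0$ to $\{|u|=1,\ |z|=1/2\}$. On a disk in $\mathbb C^2$ with this boundary, $|z|\le1/2$. So $u$ has no zeros and is constant. There is one family of standard disks, and it contributes $\rho_0(\kappa)$.

Move $L_1$ to $\{|u|=|v|=2\}$. Its two families of standard disks contribute $\rho_1(\kappa)+\rho_1(\kappa+\alpha)$. Lemma 4 now gives $\rho_0(\kappa)=\rho_1(\kappa)(1+\rho_0(\alpha))$. ∎

## 4. Proof of Theorem A

### 4.1. Cluster facts

Each seed gives an open torus $T_{\mathbf s}=\{\prod x_i\ne0\}\subset U$. The forms $\bigwedge d\log x_i$ agree up to sign. By (C1), the union of these tori has complement of codimension at least 2 in $U$. The forms therefore define a nowhere vanishing form $\Omega$ on $U$. By (C3), it has simple poles along $D$. So §2 applies.

We use the following theorem [GHKK, Theorem 0.3 and Proposition 0.14; Q1, Appendix A].

> Under (C1) and (C2), $\mathcal O(U)$ has a basis of theta functions containing the cluster monomials. In each seed they are indexed by $g\in\mathbb Z^n$, and $\vartheta_g=x^gP_g(y)$ for a polynomial $P_g$ with constant term 1. Under mutation at $k$, the index changes by
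> $$g'_k=-g_k,\qquad g_i'=g_i+[b_{ik}]_+g_k-b_{ik}\min(g_k,0)\quad(i\neq k). \tag{4}$$

We call $x^g$ the *leading monomial*. Cluster monomials may contain negative powers of frozen variables. For cluster monomials, the stated form and rule (4) hold without (C2).

Fix a mutable index $k$. Let $U_k\subset U$ be the locus where $x_i\ne0$ for all $i\ne k$. By [BFZ, Lemma 4.1], its coordinate ring is generated by $x_k$, $x_k'$ and the $x_i^{\pm1}$ with $i\neq k$. Since $b_k$ is primitive, we have $U_k\cong Y$, with
$$u=x_k,\qquad v=x_k'x^{-[-b_k]_+},\qquad z=y_k,$$
and with $z_3,\dots,z_n$ suitable monomials in the $x_i$, $i\ne k$.

Choose $\lambda\in\mathbb Z^n$ with $\langle\lambda,b_k\rangle=0$ and $\langle\lambda,b_l\rangle>0$ for $l\ne k$. The action $\lambda(\tau):x_i\mapsto\tau^{\lambda_i}x_i$ extends to $U_k$ and preserves $\Omega$. It fixes $y_k$, and it acts with positive weight on both $y_l$ and $y_l'$ for $l\ne k$.

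**Lemma 6.** *The component of $\vartheta_g$ of lowest $\lambda$-weight is $x^g(1+y_k)^{[-g_k]_+}$.*

*Proof.* Computing this component in both seeds gives $x^gp(y_k)=x'^{g'}p'(1/y_k)$, where $p,p'$ are polynomials with constant term 1. By (4),
$$p(y)=y^{[g_k]_+}(1+y)^{-g_k}p'(1/y).$$
If $g_k\ge0$, letting $y\to\infty$ shows that $p=1$. If $g_k<0$, letting $y\to0$ shows that $p'=1$. ∎

### 4.2. The tori

Let $e_i$ be the standard basis vectors, and put $G_i=x_i\vartheta_{-e_i}$. This is a polynomial in $y$ with constant term 1. Choose $\delta_{\mathbf s}<1$ such that all $|G_i-1|<1$ whenever all $|y_k|\le\delta_{\mathbf s}$.

An *$\mathbf s$-torus* is a torus $\{|x_i|=r_i\}$ on which all $|y_k|\le\delta_{\mathbf s}$. By (C1), these form a nonempty connected family. They are graded, and they are convex in $U$ by Lemma 3. Lemma 2 now defines $L_{\mathbf s}$ and the polynomials $W_{\mathbf s,j}=W_{L_{\mathbf s},j}$.

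**Proposition 7.** *If $\mathbf s$ is optimized for $D_j$, with $\operatorname{ord}_{D_j}=\operatorname{val}_m$, then $W_{\mathbf s,j}=Z^m$.*

*Proof.* Let $\eta$ be a holomorphic disk with boundary on an $\mathbf s$-torus $L$, and suppose that $\eta\cdot D_i=\delta_{ij}$. Reparametrize it so that $\eta(0)\in D_j$. A local equation of $D_j$ pulls back to a function with a simple zero. Hence, for $f\in\mathcal O(U)$, the function $f\circ\eta$ is holomorphic away from $0$ and satisfies
$$\operatorname{ord}_0(f\circ\eta)\ge\operatorname{ord}_{D_j}f .$$

Because the seed is optimized, $\operatorname{ord}_{D_j}x_i=m_i$ and $\operatorname{ord}_{D_j}\vartheta_{-e_i}=-m_i$. So $G_i\circ\eta$ is holomorphic on the whole disk. It satisfies $|G_i\circ\eta-1|<1$ on the boundary, hence everywhere, and so it has no zeros.

It follows that $x_i\circ\eta$ has order exactly $m_i$ at $0$ and no other zeros or poles. Its modulus is constant on the boundary, so $x_i\circ\eta=p_i\zeta^{m_i}$ for a constant $p_i$. Thus the only possible disk through $p\in L$ is $\zeta\mapsto\zeta^m\cdot p$.

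The vector $m$ is primitive. Adding its toric divisor to $T_{\mathbf s}$ gives $\mathbb C\times(\mathbb C^*)^{n-1}$. Since $\operatorname{ord}_{D_j}=\operatorname{val}_m$, the birational map from this variety to $X$ is an open immersion outside a proper closed subset of that divisor. For general $p$, the disk therefore exists, meets only $D_j$, and is a standard disk. It counts $+1$. ∎

**Proposition 8.** *If $\mathbf s'$ is the mutation of $\mathbf s$ at $k$, then $W_{\mathbf s',j}(Z')=W_{\mathbf s,j}(Z)$ under (1).*

*Proof.* Work in $U_k\cong Y$. Choose isotopies through tori $L(\gamma,h)$ from $L_0$ and $L_1$, respectively, to
$$\{|z|=\delta_{\mathbf s},\ |u|=|z_i|=1\}\quad\text{and}\quad\{|z|=\delta_{\mathbf s'}^{-1},\ |v|=|z_i|=1\}.$$
Choose a regular sublevel set $M$ of $\psi$ whose interior contains both isotopies. Translate everything, including $\psi$, by $\lambda(\tau)$ with $\tau>0$ small.

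The two end tori become an $\mathbf s$-torus and an $\mathbf s'$-torus. Indeed, $y_k=z$ and $y'_k=1/z$, while the other $y_l$ and $y_l'$ tend to zero.

For $i\ne k$, Lemma 6 shows that $G_i-1$ is a finite sum of regular functions on $U_k$ of positive $\lambda$-weight. So $|G_i-1|<1$ on $\lambda(\tau)M$ for small $\tau$. By Lemma 3, the set $\lambda(\tau)M$ and all tori in the translated isotopies are convex in $U$.

By Lemma 1, some weight equals a positive multiple of the translated $\psi$, plus a constant, near $\lambda(\tau)M$. Lemmas 2 and 4 then give
$$W_{\mathbf s,j}(\rho_0)=W_{\mathbf s',j}(\rho_1)$$
for the pairs of local systems in Lemma 5.

It remains to compare coordinates. In $H_1(T_{\mathbf s})=\mathbb Z^n$ we have $\alpha=e_k$ and $\deg m=\langle m,b_k\rangle$. On the second end torus $|y_k|>1$, so $x_k'$ winds $-m_k+\langle m,[b_k]_+\rangle$ times along the class $m$. Thus $\rho_0(m)=Z^m$ and $\rho_1(m)=Z'^{\,m'}$, and Lemma 5 is exactly (1). The desired identity holds at generic points, hence as an identity of rational functions. ∎

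Theorem A follows: for each $j$, apply Proposition 7 in an optimized seed, and then apply Proposition 8 along a sequence of mutations ending at $\mathbf s$. ∎

### 4.3. Comparison with toric degenerations

Let $f_0,\dots,f_N\in H^0(X,-\ell K_X)\subset\mathcal O(U)$ embed $X$. Let $\lambda$ now satisfy $\langle\lambda,b_k\rangle>0$ for all $k$. Suppose that:

* each $f_i$ has a unique term $a_ix^{g_i}$ of lowest $\lambda$-weight;
* the differences of the $g_i$ generate $\mathbb Z^n$;
* the origin is interior to the convex hull of the $g_i$.

As $\tau\to0$, the embeddings $[\tau^{-\langle\lambda,g_i\rangle}f_i]$ degenerate $X$ to a toric variety. The degenerations attached to a seed in [GHKK, FO, BCMN], from which the tori of [Ca, CKKP1, CKKP2] are built, have this form.

**Proposition 9.** *Symplectic parallel transport of the toric moment fiber over $0$ gives $L_{\mathbf s}$, up to symplectomorphism.*

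*Proof.* After rescaling $x$ by $\lambda(\tau)$, the Fubini–Study weights $\varphi_\tau$ converge smoothly on compact subsets of $T_{\mathbf s}$ to
$$\varphi_0=\ell^{-1}\log\sum|a_ix^{g_i}|^2 .$$
The moment fiber over $0$ is the critical torus $L^0$ of $\varphi_0$. Parallel transport preserves the periods of $d^c\varphi_\tau$, by Stokes' theorem. So it gives exact tori $L^\tau$ converging to $L^0$.

Choose a compactly supported cutoff function $\chi$ equal to 1 near $L^0$. For small $\tau$, the functions
$$\varphi_\tau+t\chi(\varphi_0-\varphi_\tau),\qquad 0\le t\le1,$$
are weights. The torus $L^0$ is admissible at $t=1$, and in the original coordinates it is an $\mathbf s$-torus. Moser's isotopy for this family is small and preserves exactness. It carries $L^0$ to a torus that is exact for $\varphi_\tau$ and $C^1$-close to $L^\tau$. These two tori are Hamiltonian isotopic by the Weinstein neighborhood theorem. ∎

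## 5. Recognizing the functions $\theta_j$

A *dual seed* for $\mathbf s$ is a seed $\xi_1,\dots,\xi_n$ in $\mathbb C(Z)$, with the same mutable indices, such that:

* its Laurent monomials are the $Z^m$;
* its $y$-variables are the $Z_k$;
* for mutable $k$, the exponent of $\xi_k$ in $Z^m$ is $\langle m,b_k\rangle$.

A dual seed exists by (C1). The principal part of its exchange matrix is the transpose of that of $\mathbf s$.

**Lemma 10.** *Assume (C1).*

1. *Mutating a dual seed for $\mathbf s$ at $k$ gives a dual seed for $\mathbf s'$.*
2. *Let $\Theta$ be a cluster monomial of the dual seeds, with leading monomial $Z^m$ in $\mathbf s$. If $\operatorname{ord}_{D_j}=\operatorname{val}_m$ in $\mathbf s$, then $D_j$ has an optimized seed and $\theta_j=\Theta$.*

*Proof.* (1) Put $h=\langle m,b_k\rangle$. By the dual exchange relation, the functions $Z'^{\,m'}=Z^m(1+Z_k)^{-h}$ are exactly the Laurent monomials in $\xi'$. The exponent of $\xi'_k$ is $-h$. For mutable $l\ne k$, the exponent of $\xi_l$ is $\langle m,b_l\rangle+h[-b_{kl}]_+$. These exponents equal $\langle m',b'_k\rangle$ and $\langle m',b_l'\rangle$, by the matrix mutation rule
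$$b'_k=-b_k,\qquad b'_{kl}=-b_{kl},\qquad b'_{il}=b_{il}+[b_{ik}]_+b_{kl}+b_{ik}[-b_{kl}]_+\quad(i,l\ne k).$$
Finally, (1) gives $Z'_k=Z_k^{-1}$ and $Z'_l=Z_lZ_k^{[b_{lk}]_+}(1+Z_k)^{-b_{lk}}$. This is the mutation rule for the $y$-variables of the transposed matrix.

(2) Apply Lemma 6 to $\Theta$ and the dual seeds. The component of lowest weight is
$$Z^m(1+Z_k)^{[-h]_+}=Z'^{\,m'}(1+1/Z_k')^{[h]_+}.$$
So the leading exponent of $\Theta$ in $\mathbf s'$ is $m''=m'-[h]_+e_k$. Its $k$-th entry is
$$-m_k+\min\big(\langle m,[b_k]_+\rangle,\langle m,[-b_k]_+\rangle\big)=\operatorname{val}_m(x_k').$$
The initial forms of the $x_i'$ for $\operatorname{val}_m$ are algebraically independent. Hence $\operatorname{val}_m$ in $\mathbf s$ equals $\operatorname{val}_{m''}$ in $\mathbf s'$.

The hypothesis of (2) thus holds in every seed. In a seed where $\Theta$ is a monomial $Z^m$ in the cluster variables, its mutable exponents $\langle m,b_k\rangle$ are nonnegative. That seed is optimized, and $\theta_j=\Theta$. ∎

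## 6. Proof of Theorem B

Let $a_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$. Write $\mathsf f_i(t)$ for the negative simple root subgroups, in $G$ or in its dual. Fix a reduced word $w=s_{i_1}\cdots s_{i_n}$. Let $k^+$ and $k^-$ be the next and previous positions carrying the letter $i_k$. If there is no next position, put $k^+=\infty$. If there is no previous position, put $x_{k^-}=1$.

The Schubert cell $BwB/B$ maps isomorphically onto the open cell of $G/P$. Its open subset $U=N_-\cap BwB$ is the open projected Richardson variety. We use three known facts, valid for any Weyl group element in any Lie type.

**(a)** [BZ, BFZ, SW] The ring $\mathcal O(U)$ is an upper cluster algebra with a reddening sequence. Reduced words give mutation-equivalent seeds. The seed $\mathbf s$ of our word has torus $\{\mathsf f_{i_1}(t_1)\cdots\mathsf f_{i_n}(t_n)\}$. An index $k$ is mutable exactly when $k^+<\infty$, and
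$$
t_l=\frac{1}{x_lx_{l^-}}\prod_{k<l<k^+}x_k^{-a_{i_ki_l}},\qquad y_k=\frac{t_{k^+}}{t_k}. \tag{5}
$$

**(b)** [SW] The $x_k$ are regular on $BwB/B$. They are coordinates on the locus where the mutable ones are nonzero. The complement of $U$ in the cell is the union of the zero loci of the frozen variables. Each such locus is irreducible, being the intersection of the cell with an opposite Schubert divisor.

**(c)** [Q2] The twist automorphism of $U$ permutes the cluster monomials. The $x_k$ are twists of the minors $\Delta_{s_{i_1}\cdots s_{i_k}\omega_{i_k}}$. Hence $\Delta_{w'\omega_j}$ is a cluster monomial whenever $w'$ is a prefix of a reduced word for $w$. For $w'=w$, it is a unit.

By (5), the $t_l$ form a basis of the monomial lattice, so the $b_k$ are part of a basis. Thus (C1) and (C2) hold.

The boundary of $U$ in $G/P$ has two kinds of components.

* The divisors $D_i$ come from (b). If $k$ is the last occurrence of $i$, then $\operatorname{ord}_{D_i}=\operatorname{val}_{e_k}$.
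* The Schubert divisors are $E_j=\overline{Bs_jwP/P}$, for $s_jw<w$.

For $E_j$, let $p$ be the position with $s_{i_1}\cdots s_{i_{p-1}}\alpha_{i_p}=\alpha_j$. Deleting this position gives a reduced word for $s_jw$. The birational parametrization by $t$ therefore extends across $t_p=0$ and maps this divisor dominantly to $E_j$. Hence $\operatorname{ord}_{E_j}$ is the monomial valuation with
$$\operatorname{ord}_{E_j}t_l=\delta_{lp}. \tag{6}$$

### 6.1. The mirror is $U^\vee$

Put
$$\nu_k=\sum_{l\ge k,\ i_l=i_k}e_l,\qquad c_k=Z^{\nu_k}.$$
By (5),
$$
\operatorname{val}_{\nu_k}(t_l)=\begin{cases}0&l<k,\\-1&l=k,\\-a_{i_ki_l}&l>k.\end{cases} \tag{7}
$$
Identify $\mathbb C(Z)$ with $\mathbb C(U^\vee)$ through the parametrization
$$\mathsf f_{i_n}(c_n)\cdots\mathsf f_{i_1}(c_1).$$

Apply (a) to the dual group and the reversed word. Label the mutable variable belonging to the pair $(k,k^+)$ by $k$. Its $y$-variable is $c_k/c_{k^+}=Z_k$. By (5) for the transposed Cartan matrix, the exponent of this variable in $c_l$ is

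* $-1$ if $l=k$ or $l=k^+$;
* $-a_{i_li_k}$ if $k<l<k^+$;
* $0$ otherwise.

By (7), this exponent equals $\operatorname{val}_{\nu_l}(t_{k^+}/t_k)=\langle\nu_l,b_k\rangle$. So we have a dual seed. By Lemma 10(1), the mirror charts are exactly the cluster tori of $U^\vee$.

### 6.2. The divisor $D_i$ gives $\chi_i$

Let $k_1<\dots<k_r$ be the occurrences of $i$. Then
$$\chi_i=\sum_ac_{k_a}=Z_{k_r}\Big(1+Z_{k_{r-1}}\big(1+\cdots(1+Z_{k_1})\big)\Big).$$
By (5), $b_{k_{a+1},k_a}=-1$, and the entries between nonconsecutive occurrences vanish. Mutation at $k_1$ replaces $Z_{k_2}$ by $Z_{k_2}(1+Z_{k_1})$. It changes neither the later $Z_{k_a}$ nor the matrix entries among $k_2,\dots,k_r$.

Mutating successively at $k_1,\dots,k_{r-1}$ therefore makes $\chi_i$ a Laurent monomial. Since $\chi_i$ is regular on $U^\vee$, its mutable exponents are nonnegative. So it is a cluster monomial. Its leading monomial in $\mathbf s$ is $Z_{k_r}$. By Lemma 10(2), $D_i$ has an optimized seed and contributes $\chi_i$.

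### 6.3. The divisor $E_j$ gives $F_j$

Since $w^{-1}s_j$ is a prefix of $w^{-1}$, fact (c) shows that $F_j$ is a cluster monomial. The dual $y$-variables are $c_k/c_{k^+}$. So its leading monomial is its largest monomial in the lexicographic order with $c_n>\dots>c_1$. We compute this monomial for the denominator and the numerator.

Let $\gamma_l=s_{i_l}\cdots s_{i_1}\omega_j^\vee$. Let $\gamma_l'$ be the same expression with the reflection in position $p$ omitted. Put
$$\mu_l=\langle\gamma_{l-1},\alpha_{i_l}\rangle,\qquad \mu_l'=\langle\gamma'_{l-1},\alpha_{i_l}\rangle\ \ (l\ne p),\qquad\mu_p'=0.$$
These numbers are nonnegative, because both words are reduced. Also $\mu_p=\langle\omega_j^\vee,\alpha_j\rangle=1$.

Let $v_\gamma$ be an extremal vector, and let $\mathsf e_i(c)$ be the transpose of $\mathsf f_i(c)$. The polynomial $\mathsf e_i(c)v_\gamma$ has degree $[-\langle\gamma,\alpha_i\rangle]_+$. Its top coefficient is $v_{s_i\gamma}$ if this degree is positive, and $v_\gamma$ otherwise.

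Apply this successively for $l=n,\dots,1$. Starting from $\gamma_n=w^{-1}\omega_j^\vee$, we pass through the weights $\gamma_l$ and obtain the leading monomial $\prod c_l^{\mu_l}$. Starting from $\gamma_n'=w^{-1}s_j\omega_j^\vee$, we pass through the weights $\gamma'_l$ and obtain $\prod c_l^{\mu_l'}$. In the second case the degree at position $p$ is zero, because $\langle\gamma'_p,\alpha_{i_p}\rangle=1$. Thus $F_j$ has leading exponent
$$m=\sum_l(\mu_l'-\mu_l)\nu_l.$$

Since $\gamma_{l-1}=\omega_j^\vee-\sum_{k<l}\mu_k\alpha_{i_k}^\vee$, and likewise for $\gamma'_{l-1}$, we have
$$\mu_l+\sum_{k<l}a_{i_ki_l}\mu_k=\delta_{j,i_l},\qquad \mu'_l+\sum_{k<l}a_{i_ki_l}\mu'_k=\delta_{j,i_l}-\delta_{lp}.$$
Subtracting and using (7) gives $\operatorname{val}_m(t_l)=\delta_{lp}$. By (6), $\operatorname{val}_m=\operatorname{ord}_{E_j}$. Lemma 10(2) shows that $E_j$ has an optimized seed and contributes $F_j$.

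This proves (C3) and $\sum\theta_j=\mathcal F$. Theorem B now follows from Theorem A. ∎

**Example.** For the three-dimensional quadric, the theorem gives
$$W=c_1+c_2+c_3+\frac{c_1+c_3}{c_1c_2c_3}.$$
The constant terms of $W^3$ and $W^6$ are $12$ and $540$, in agreement with the regularized quantum period of the quadric.

## 7. Proof of Corollary C

By Lemma 10(1), each $\theta_j$ is a cluster monomial for the dual seeds. It therefore has nonnegative coefficients in every chart [GHKK]. Let $\Pi_{\mathbf s}$ be the Newton polytope of $W_{L_{\mathbf s}}$.

For a theta function $\vartheta_g$, consider the monomial valuation of $\mathbb C(Z)$ that sends $Z_i$ to $g_i$. By (1) and (4), it is independent of the seed. In a seed optimized for $D_j$, its value on $\theta_j=Z^m$ is $\langle m,g\rangle=\operatorname{ord}_{D_j}\vartheta_g$. Hence, in every seed,
$$
\min_{m\in\Pi_{\mathbf s}}\langle m,g\rangle=\min_j\operatorname{ord}_{D_j}\vartheta_g. \tag{8}
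$$
For $g\ne0$, the function $\vartheta_g$ is nonconstant, so the right side is negative. Thus $0$ is interior to $\Pi_{\mathbf s}$. It follows that $W_{L_{\mathbf s}}$ attains a minimum on $\mathbb R_{>0}^n$, and this minimum is a critical point. A monotone torus whose potential has a critical point is non-displaceable [Sh, Proposition 4.2].

Symplectomorphic tori have lattice-isomorphic Newton polytopes. Fix a polytope $\Pi$. Consider the seeds with $\Pi_{\mathbf s}\cong\Pi$, choosing an identification for each.

By (8), some terms of $W_{L_{\mathbf s}}$ have $\langle m,b_k\rangle=-h<0$. The potential remains Laurent under (1), so the sum of these terms is divisible by $(1+Z_k)^h$. Therefore $e_k\in\Pi-\Pi$. This leaves finitely many possibilities for the tuple of mutable vectors $(e_k)$.

For each such tuple, fix integral covectors $g^{(l)}$ with $\langle e_k,g^{(l)}\rangle=\delta_{kl}$ for all mutable $k,l$. In each of our seeds, $\vartheta_{g^{(l)}}$ is $x_l$ times a frozen monomial. By (8), its pole order along $D$ is at most an integer $C$ depending only on $\Pi$. Only finitely many theta functions lie in the finite-dimensional space $H^0(X,\mathcal O(CD))$.

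So these seeds contain only finitely many cluster variables up to frozen monomials. In infinite type there are infinitely many cluster variables even after the frozen variables are set to 1. Hence infinitely many polytopes $\Pi$ occur. ∎
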